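\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\Be}{\mathcal S}
\newcommand{\Lo}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Finite time blow-up under a small $C^\infty$ force for planar flows of finitely extensible dumbbells with internal friction}
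\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\underline{\bf Abstract}

We couple the two-dimensional Navier-Stokes equations to non-Brownian dumbbells whose internal friction becomes infinite at full extension. The extra stress is dissipative and has the size of the velocity gradient, as for FENE dumbbells in strong flows. For every viscosity and every concentration, we prove that an arbitrarily small $C^\infty$ force can drive the fluid from rest, with a spatially uniform polymer distribution, to a singularity in finite time. Polymers aligned along concentric circles amplify a rotating strain on its way to the centre, and the amplified strain aligns them on still smaller circles. The regularity question for the FENE model itself is not settled here.

\section{Introduction}

Masmoudi \cite{M13} constructed global weak solutions of the FENE dumbbell model and asked whether smooth solutions are global in two dimensions. The Navier-Stokes equations alone are regular in the plane, so the question is whether polymers can create a singularity.

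The known large data regularity results in the plane need more than the energy. Constantin and Masmoudi \cite{CM08} treat rigid rods when the extra stress is bounded. The co-rotational FENE model, where the flow does not stretch the polymers, is treated in \cite{LZZ08,M08}. La \cite{La19} allows a stress as large as the velocity gradient, but uses diffusion in space. For rods with such a stress and no spatial diffusion, Lions and Masmoudi \cite{LM07} obtained weak solutions. For non-Brownian particles in Stokes flow, Duerinckx \cite{Du23} derived a kinetic model and solved it on $[0,T]$ when the concentration is small in terms of $T$ and the data.

Finite extensibility is what makes the stress this large: a fully stretched polymer must carry whatever tension prevents further stretching. We study a family of models with this feature and show that planar regularity fails for all of them.

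We design the flow so that the residual of the momentum equation stays smooth up to the singular time. This strategy was used by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} for the porous media equation, and by OpenAI for the three-dimensional Navier-Stokes equations (see Lei and Ren \cite{LR26}). Our mechanism is different and does not rely on inertia. It combines two classical effects. One is the stress singularity at the centre of a cylindrically orthotropic body, which goes back to Voigt and Lekhnitskii (see \cite{Bo18,JHCA}). The other is the mean drift produced by an oscillating flow, which goes back to Stokes. The iteration in Section \ref{pulse} follows the idea of Neishtadt's averaging scheme \cite{Ne84}.

\subsection{The model}

The elongation $R$ of a dumbbell lies in the unit disc $B$. We neglect Brownian motion and elastic recoil, as one does formally at infinite Weissenberg number. Then $\dot R=\nabla u\,R-\mathcal F$, where $\mathcal F$ is the connector force. We take for $\mathcal F$ an internal friction \cite{BCAH87} that locks at full extension:
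\[
\mathcal F=\frac{|R|^q}{1-|R|^q}\,\frac{R\cdot\dot R}{|R|^2}\,R,\qquad\hbox{that is,}\qquad \mathcal F=|R|^{q-2}(R\cdot\nabla u\,R)\,R .
\]
Here $q\ge2$ is an even integer. The distribution $\psi(t,x,R)$ and the velocity $u(t,x)$ solve
\begin{equation}\label{micro}
\left\{\begin{array}{l}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=\div\tau+f,\qquad\div u=0,\\[3pt]
\partial_t\psi+u\cdot\nabla\psi=\div_R\big[(-\nabla u\,R+\mathcal F)\psi\big],\\[3pt]
\tau=\kappa\int_BR\otimes\mathcal F\,\psi\,dR .
\end{array}\right.
\end{equation}
The constant $\kappa>0$ measures the concentration. The domain $\Omega$ is $\R^2$, a torus, or a smooth bounded domain with $u=0$ on $\partial\Omega$. No condition is needed on $\partial B$, since the drift is tangent to it. We have $\tau:\nabla u\ge0$, and $|\tau|\le\kappa|\nabla u|$ when $\int\psi\,dR=1$. The polymers only dissipate energy.

The two ends of the family have simple interpretations.
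\begin{itemize}
\item For large $q$ the connector acts only near $\partial B$. Formally, a strongly stretched FENE dumbbell does the same: its force tends to $\mathbf 1_{|R|=1}(R\cdot\nabla u\,R)_+R$. The difference is that our connector also resists compression.
\item For $q=2$, the unit vector $(R,\pm\sqrt{1-|R|^2})$ solves Jeffery's equation. Then \eqref{micro} describes the planar flows of a suspension of rigid non-Brownian fibres.
\end{itemize}

\section{Statement of the results}

By a smooth solution we mean one for which $u$ and $\psi-\psi_0$ are continuous in time with values in every Sobolev space.

\begin{theo}\label{main}
Let $q\ge2$ be even and let $\nu,\kappa>0$. There is a radial probability density $\psi_0\in C^\infty_c(B)$ with the following property. For every $m\in\mathbb N$ and $\sigma>0$ there are $T<\infty$ and a force
\[
f\in C_c^\infty\big((0,\infty)\times\Omega\big),\qquad\|f\|_{C^m_{t,x}}\le\sigma,
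\]
such that \eqref{micro} with the data $u(0)=0$, $\psi(0,x,R)=\psi_0(R)$ has a unique smooth solution on $[0,T)$, and
\[
\limsup_{t\to T}\|\nabla u(t)\|_{L^\infty}=\limsup_{t\to T}\|\nabla_x\psi(t)\|_{L^\infty}=\infty .
\]
The function $\psi$ has no continuous extension to $t=T$. Up to time $T$, the velocity and the gradient of the flow map stay bounded, and $\psi$ is supported in a fixed compact subset of $B$.
\end{theo}

\begin{rem}
1) The force is smooth through the time $T$. There is no threshold on $\kappa/\nu$.

2) By the last assertion, the singularity does not come from $\partial B$ or from unbounded deformation.

3) The theorem concerns \eqref{micro}, not the FENE model of \cite{M13}. It shows that dissipation, finite extensibility and the bound $|\tau|\le\kappa|\nabla u|$ do not imply regularity in the plane.
\end{rem}

Here is the mechanism. Suppose the polymers are stretched along circles for $|x|\gtrsim r$ and are short for $|x|\lesssim r$. A strain applied from outside is then amplified by a negative power of $r$ at the centre. If its axes rotate quickly, it leaves behind a differential rotation, which stretches the polymers along smaller circles. Thus $r$ decreases. The frequency needed to reach $r=0$ in finite time is only a power of $|\log r|$, so the gain beats all derivatives of the applied strain.

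Section \ref{prem} sets the notation and solves a linear Stokes problem. Section \ref{pulse} constructs one pulse of rotating strain and computes its effect. Section \ref{aprio} gives estimates for an infinite sequence of pulses. Section \ref{proof} turns this sequence into an exact solution.

\section{Preliminaries}\label{prem}

After a dilation we may assume that $\Omega$ contains $[-3,3]^2$. Dividing the momentum equation by $2\nu$ and renaming $\kappa$, $p$, $f$, we may assume that $2\nu=1$, with a constant $\varrho>0$ in front of $\partial_tu+u\cdot\nabla u$.

\subsection{Complex notation and twists}

We identify $\R^2$ with $\mathbb C$ and write $z=\rho e^{i\theta}$, $D=\rho\partial_\rho$. For a function $g$ we write $g=\sum g_m(\rho)e^{im\theta}$. A real matrix acts as $v\mapsto\mathsf Av+\mathsf B\bar v$, and its divergence is $2(\db\mathsf A+\partial\mathsf B)$. The rate of strain is $v\mapsto S\bar v$ with $S=\db u$.

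Put $R=U(1+|U|^q)^{-1/q}$. The equation for $R$ becomes $\dot U=\nabla u\,U$. Hence $\psi$ is determined by the gradient of the flow map. Up to a pressure, the total stress is $v\mapsto\Sigma\bar v$, where
\[
\Sigma=S+\frac\kappa4\int\Phi(U)S\,\psi\,dR,\qquad\Phi(U)S=2|R|^{q-2}\Re(S\bar R^2)\,R^2 .
\]

Fix a random vector $Y\in\mathbb C$ with a smooth, radial, compactly supported density. Let $\eps<\kappa/4$ and $\delta$ be small. We define $\psi_0$ by letting $U=\delta Y$ with probability $4\eps/\kappa$, and $U=\delta^2Y$ otherwise. The second population will be negligible. Its role is to allow any $\kappa$.

A \emph{twist} is a map $z\mapsto ze^{i\Theta(\rho)}$. We call $\eta=\delta D\Theta$ its \emph{profile}. Profiles add under composition. Since $Y$ is isotropic, after a twist the first population at the point $z$ has the law of
\begin{equation}\label{U}
U=\delta Y+i\eta\,e^{i\theta}\Re(e^{-i\theta}Y)=\delta Y+\tfrac i2\big(\eta Y+e^{2i\theta}\eta\bar Y\big).
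\end{equation}
After a further deformation with gradient $F$, we have $\Sigma=S+\eps\M(F)S$ with
\[
\M(F)=\E\,\Phi(FU)+\Big(\frac\kappa{4\eps}-1\Big)\E\,\Phi(\delta FU).
\]
This field commutes with rotations. Let $\M^0(F)$ be its value at $\delta=0$, for fixed $\eta$. Then
\begin{equation}\label{mu}
\M^0(I)S=\mu(\eta)\,(S+e^{4i\theta}\bar S),\qquad\mu(\eta)=\E\,\frac{|\eta\Re Y|^d}{(1+|\eta\Re Y|^q)^{d/q}},\qquad d=q+2 .
\end{equation}
The function $\mu$ is even and increases from $0$ to $1$ on $[0,\infty)$. With $K=\E|\Re Y|^d$,
\begin{equation}\label{muprop}
\mu(\eta)\le K|\eta|^d,\qquad\mu(\eta)\sim K|\eta|^d\ \ (\eta\to0),\qquad|\mu'(\eta)|\le\frac C{1+|\eta|}.
\end{equation}

\subsection{Norms}

Let $\jz=\max(1,|z|)$. Let $|g|_{k,z}$ be the $C^{k,3/4}$ norm of $g(z+\jz\,\cdot)$ on the disc of radius $1/2$, and let $[g]_z$ be the corresponding $C^{0,3/4}$ seminorm. Our basic norm is
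\[
\|g\|=\sup_z\jz^\eps|g|_{0,z}.
\]
Displacements and velocities will be odd in $z$. Gradients, stresses and pressures will be even.

For a profile, put $|\eta|^*_{k,z}=|\eta|_{k,z}+|e^{2i\theta}\eta|_{k,z}$. We always assume that this is bounded in $z$ for each $k$, so that $\eta(0)=0$. The profile is \emph{admissible} if
\begin{equation}\label{adm}
|\eta|_{0,z}\le\eps^{-2},\qquad|\mu(\eta)|_{0,z}\le C_0\quad\hbox{for all }z,\qquad\mu(\eta)\ge\tfrac34\quad\hbox{for }\rho\ge C_0 .
\end{equation}
The constant $C_0$ depends only on $q$ and $Y$ and is fixed in Section \ref{aprio}. We then choose $\eps$ small, and after that $\delta$ small. Constants in $\lesssim$ and $O(\cdot)$ depend only on $q,Y,C_0$. Constants in $O_\eps(\cdot)$ may also depend on $\eps,\kappa,\varrho$, but not on $\delta$.

For admissible $\eta$, the field $\M(F)$ is holomorphic in the entries of $F$ near $I$. Moreover $\M=\M^0+O_\eps(\delta)$ in $\sup_z|\cdot|_{0,z}$, together with derivatives in $F$.

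To follow higher derivatives we use
\begin{equation}\label{adapted}
\tn g=\sup_z\jz^\eps\big(|g|_{0,z}+\lambda(z)|g|_{k,z}\big),\qquad\lambda(z)=\lambda_0\min(1,r\jz)^\gamma,
\end{equation}
where $k\ge1$, $\gamma\ge0$ and $\lambda_0,r\in(0,1]$. This norm is \emph{adapted} to $\eta$ if $\lambda(z)|\eta|^*_{k,z}\le1$ for all $z$. The Leibniz and Moser inequalities in H\"older spaces are linear in the highest norm. By \eqref{U}, products and the nonlinear function $\M$ therefore obey the same estimates in an adapted norm as in $\|\cdot\|$. The constants depend on $k,\gamma,\eps$, but not on $\lambda_0$, $r$ or $\eta$.

\subsection{The Stokes problem around a twist}

We write $\mu$ for $\mu(\eta(\rho))$ and set
\[
G(\rho)=\exp\Big(-2\eps\int_0^\rho\mu\,\frac{d\rho'}{\rho'}\Big),\qquad Ng(\rho)=2\rho^2\int_\rho^\infty g\,\frac{d\rho'}{\rho'^3},\qquad H=G\,N(\mu G).
\]
For small $\eps$, \eqref{adm} gives
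\begin{equation}\label{G}
G(\rho)/G(\rho')\le2\big(\langle\rho'\rangle/\langle\rho\rangle\big)^{3\eps/2}\qquad(\rho'\le\rho).
\end{equation}
Consider the linear system
\begin{equation}\label{lin}
\partial\big(S+\eps\M(I)S+\mathsf B\big)+\db(\mathsf A-p)=0,\qquad\Re\partial V=\mathsf b,\qquad S=\db V .
\end{equation}

\begin{lem}\label{linear}
Let $\eta$ be admissible.

(a) There is a linear map $\mathcal T:(\mathsf A,\mathsf B,\mathsf b)\mapsto(V,p)$ solving \eqref{lin}, with $\|(\nabla V,p)\|\le C_\eps\|(\mathsf A,\mathsf B,\mathsf b)\|$.

(b) The homogeneous system has a solution $(V^*,p^*)$ such that $\db V^*$ contains only the modes $0$ and $4$, and, in the norm $\|\cdot\|$,
\begin{gather*}
\db V^*=G+O(\eps),\qquad\partial V^*=-i\Im W,\qquad p^*=\Re W,\qquad W=k_+e^{2i\theta}+k_-e^{-2i\theta},\\
k_+=\eps\big(\mu G-3N(\mu G)\big)+O(\eps^2),\qquad k_-=O(\eps).
\end{gather*}

(c) The map $\mathcal T$ and the pair $(\nabla V^*,p^*)$ are bounded in every adapted norm, with bounds depending only on $k,\gamma,\eps$.
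\end{lem}

Part (b) is the amplification: the strain is larger at the centre than at radius $\rho$ by the factor $1/G(\rho)$.

\begin{proof}
Let $\Be$ be the Beurling transform, $\Be\db=\partial$, and let $\Be^*$ be its inverse. Both are bounded for $\|\cdot\|$, with norm $O(1/\eps)$. With $\Xi=\eps\M(I)S+\mathsf B$, the system \eqref{lin} holds if
\begin{equation}\label{rep}
\partial V=\mathsf b-i\Im(\mathsf A+\Be\Xi),\qquad p=\mathsf b+\Re(\mathsf A+\Be\Xi),\qquad S=\Be^*\partial V .
\end{equation}
So it suffices to solve
\[
S=\eps\K\M(I)S+S^0,\qquad\K\Xi=\tfrac12(\Be^{*2}\bar\Xi-\Xi),\qquad S^0=\K\mathsf B+\Be^*(\mathsf b-i\Im\mathsf A).
\]
The kernel of $\Be^{*2}$ is $2e^{4i\theta}/(\pi\rho^2)$. We subtract from it, in the region $|z'|>|z|$ of the integration variable, its value at $z=0$. The remaining kernel is $O(|z|/|z'|^3)$ for $|z'|>2|z|$. The local H\"older estimate for singular integrals then gives
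\[
\K\Xi=2\int_\rho^\infty\overline{\Xi_4}\,\frac{d\rho'}{\rho'}+\K^\flat\Xi,\qquad\|\K^\flat\Xi\|\lesssim\|\Xi\|,
\]
uniformly in $\eps$.

We look for $S=a(\rho)+S^\flat$. By \eqref{mu}, if $\delta$ is small,
\[
(\M(I)S)_4=\mu\bar a+g,\qquad\|g\|\lesssim\eps\|a\|+\|S^\flat\|,\qquad g(0)=0 .
\]
Given $a_0\in\mathbb C$, we solve
\[
Da+2\eps\mu a=-2\eps\bar g,\quad a(0)=a_0,\qquad S^\flat=\eps\K^\flat\M(I)(a+S^\flat)+S^0 .
\]
By \eqref{G} and variation of constants, the first equation gives $\|a-a_0G\|\lesssim\|g\|$. The second gives $\|S^\flat-S^0\|\lesssim\eps(\|a\|+\|S^\flat\|)$. Hence the square of the associated affine map is a contraction for small $\eps$. Since $a$ decays at infinity, it equals $2\eps\int_\rho^\infty\overline{(\M(I)S)_4}\,d\rho'/\rho'$, so $S$ solves the required equation. Taking $a_0=0$ proves (a).

For (b), take $a_0=1$ and no source. The iteration preserves the fields with modes $0$ and $4$. It gives $S=G+O(\eps)$, $\Xi_4=\eps\mu G+O(\eps^2)$ and $\Xi_0=O(\eps)$. The equation $\db W=\partial\Xi$ for $W=\Be\Xi$ reads $(D-2)k_+=(D+4)\Xi_4$ and $(D+2)k_-=D\Xi_0$. Thus
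\[
k_+=\Xi_4-3N\Xi_4,\qquad k_-=\Xi_0-2\rho^{-2}\int_0^\rho\Xi_0\,\rho'd\rho',
\]
and (b) follows from \eqref{rep}.

Finally, \eqref{lin} is a Stokes system whose coefficients are uniformly H\"older continuous at scale $\jz$ and close to constants. Write $\mathsf s=(\mathsf A,\mathsf B,\mathsf b)$. The interior Schauder estimate \cite{ADN}, differentiated $k$ times and combined with interpolation, gives
\[
|(\nabla V,p)|_{k,z}\le C\sup_{|z'-z|\le\frac34\jz}\Big(|\mathsf s|_{k,z'}+(1+|\eta|^*_{k,z'})\,|(\nabla V,p,\mathsf s)|_{0,z'}\Big).
\]
The values $\lambda(z)$ and $\lambda(z')$ are comparable, so (c) follows.
\end{proof}

\section{One pulse of rotating strain}\label{pulse}

\subsection{The equations in a rotating frame}

Let $r$ be small, in terms of $\eps$ and $\delta$, and put
\begin{equation}\label{param}
n=\lceil\log^2r\rceil,\qquad\ell=n^{-6},\qquad h=12\,\eps\delta\,n^{-4}.
\end{equation}
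We use the variables $z=x/r$ and $s=n^6t$, up to a shift of time. Let $\vartheta(z)$ be a fixed smooth radial cut-off in the variable $rz/\ell$, equal to $1$ for $|z|\le\ell/r$ and to $0$ for $|z|\ge2\ell/r$.

The fluid starts in a twisted state with admissible profile $\eta$. We look for a further motion of the form
\begin{equation}\label{ansatz}
z\mapsto e^{-in^2s}Z(s,e^{in^2s}z),\qquad Z=z+\xi .
\end{equation}
On vector fields put $\Lo=\partial_\theta-i$ and $\D=\partial_s+n^2\Lo$. Write $F=\nabla Z$, $P=\partial Z$ and $Q=\db Z$. If $\det F=1$, a velocity $V$ given in Lagrangian variables has the Eulerian strain and stress
\[
S=P\,\db V-Q\,\partial V,\qquad\boldsymbol\sigma v=-pv+\Sigma\bar v,\qquad\Sigma=S+\eps\M(F)S .
\]
We take these formulas as definitions for every $F$. Since $\M$ commutes with rotations, the unforced equations in the region $\vartheta=1$ are
\begin{equation}\label{lag}
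\D\xi=V,\qquad\Re(\bar P\,\partial V-\bar Q\,\db V)=0,\qquad\div(\boldsymbol\sigma\cof F)=\varrho r^2n^6\,\vartheta\,\D V .
\end{equation}

Let $\Pi$ be the projection on the fields $z\zeta(\rho)$, obtained by averaging over rotations. The operator $\Lo$ multiplies the mode $e^{i(m+1)\theta}$ by $im$. On $\ker\Pi$, its inverse is an average of rotations with a bounded weight, so it is bounded in all our norms.

\begin{prop}\label{step}
There are smooth $(\xi,V,p)$, defined for $s\in\R$, with $\xi(-\infty)=0$ and $\xi(+\infty)=z\zeta_\infty(\rho)$, and with the following properties.

(a) In the norm $\|\cdot\|$, and in any adapted norm once $n\ge n(k,\gamma)$,
\[
\nabla\xi=O(n^{-3}),\qquad(\nabla V,p)=O(n^{-1}e^{-|s|}),\qquad\nabla\xi(s)-\nabla\xi(\pm\infty)=O(e^{-|s|})\quad(\pm s\ge0).
\]
The equations \eqref{lag} hold up to three errors: a field whose gradient is $O(e^{-n-|s|})$, a function of that size, and the divergence of a matrix of that size. The same bounds hold for derivatives in $s$. Here the constants may depend on $\eps,k,\gamma$.

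(b) Put $\Theta=\vartheta\arg(1+\zeta_\infty)$. Then
\begin{equation}\label{incr}
\delta D\Theta=h\,(H+e),\qquad e(0)=0,\qquad|e|_{0,z}\lesssim\eps\jz^{-\eps/2}.
\end{equation}

(c) The quantity $|\delta D\Theta|^*_{k,z}$ is bounded in $z$ for every $k$. In an adapted norm, once $n\ge n(k,\gamma)$,
\[
\lambda(z)\,|\delta D\Theta|^*_{k,z}\le C_{k,\gamma,\eps}\,h\,\jz^{-\eps}.
\]
\end{prop}

\subsection{Proof of (a) and (c)}

We write the last two equations of \eqref{lag} in the form \eqref{lin}, with a source $\mathsf s(\xi,V,p)$. The source has two parts. The first is linear in $(\nabla V,p)$, holomorphic in $\nabla\xi$, and vanishes at $\nabla\xi=0$. The second is the Cauchy transform of the inertial term. That term is supported in $|z|\le2\ell/r$, and $|V|\lesssim\jz^{1-\eps}\|\nabla V\|$. Its Cauchy transform therefore has norm at most
\[
C\ell^2n^6\big(n^2\|\nabla V\|+\|\partial_s\nabla V\|\big).
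\]
By interior regularity for $\db$, the same holds in adapted norms.

Start from zero and define
\begin{align*}
(V,p)_{l+1}&=n^{-1}\sech s\,(V^*,p^*)+\mathcal T\mathsf s(\xi_l,V_l,p_l),\\
\xi_{l+1}&=\int_{-\infty}^s\Pi V_{l+1}+(n^2\Lo)^{-1}(1-\Pi)(V_{l+1}-\partial_s\xi_l).
\end{align*}
We regard the $l$-th iterate as a holomorphic function of $s$ in the strip $|\Im s|<1-l/(2n)$, with values in the complexification of our real Banach space. We measure $(\nabla V,p)$ and $\nabla(1-\Pi)\xi$ with the weight $e^{|\Re s|}$, and $\nabla\Pi\xi$ without weight. By Cauchy's inequality, $\partial_s$ costs a factor $Cn$ from one strip to the next.

Let $A_l$ and $B_l$ be the norms of the $l$-th increments of $(\nabla V,p)$ and of $\nabla\xi$. Since $\Pi V^*=0$, we have $A_1\le Cn^{-1}$ and $B_1\le Cn^{-3}$. As long as the iterates obey twice these bounds,
\[
A_{l+1}\le C(n^{-3}A_l+n^{-1}B_l),\qquad B_{l+1}\le C(A_{l+1}+n^{-1}B_l).
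\]
Here we used $\ell^2n^8=n^{-4}$. Hence $A_l+B_l\le Cn^{-4}(C/n)^{l-2}$ for $2\le l\le n$, which also closes the induction.

We take $(\xi,V,p)$ to be the $n$-th iterate. The errors in \eqref{lag} are $\partial_s(1-\Pi)(\xi_n-\xi_{n-1})$ and the difference of the sources at the last two iterates. This proves (a), with Cauchy's inequality for the derivatives in $s$. We also obtain, with $c=n^{-1}\sech s$,
\begin{equation}\label{first}
(\nabla V,p)=c\,(\nabla V^*,p^*)+O_\eps(n^{-4}e^{-|s|}),\qquad\nabla\xi=c\,\nabla(n^2\Lo)^{-1}V^*+O_\eps(n^{-4}),
\end{equation}
and likewise in adapted norms. If $n<n(k,\gamma)$, the adapted norms are still finite, because there are finitely many iterations and each of them satisfies Moser's inequality.

By \eqref{first}, the gradient of $\xi_\infty=z\zeta_\infty$ is $O(n^{-4})$ in adapted norms. We have
\[
\zeta_\infty(z)=\int_0^12t\,\partial\xi_\infty(tz)\,dt,\qquad D\zeta_\infty=2(\partial\xi_\infty-\zeta_\infty),\qquad e^{2i\theta}D\zeta_\infty=2\,\db\xi_\infty .
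\]
The first formula bounds $\|\zeta_\infty\|$ and all derivatives for $|z|\le2$. The second then bounds the derivatives for $|z|\ge1$. The third, and its reflection under $z\mapsto\bar z$, bound $e^{2i\theta}D\zeta_\infty$ and $e^{2i\theta}\overline{D\zeta_\infty}$. Since
\begin{equation}\label{DT}
D\Theta=\vartheta\,\Im\frac{D\zeta_\infty}{1+\zeta_\infty}+(D\vartheta)\arg(1+\zeta_\infty),
\end{equation}
we get (c).

\subsection{The mean shear: proof of (b)}

We balance the torque on the material curve $Z(\{|z|=\rho\})$. The traction on it is $ip\,\partial_\theta Z+i\Sigma\,\partial_\theta\bar Z$ per unit angle. The stress is symmetric. The inertial term and the error in \eqref{lag} form the divergence of a matrix of norm $O_\eps(n^{-5}e^{-|s|})$. Denoting the mean in $\theta$ by brackets, the divergence theorem gives
\[
\rho^{-2}\big\langle p\Re(\bar Z\partial_\theta Z)+\Re(\Sigma\bar Z\partial_\theta\bar Z)\big\rangle=O_\eps(n^{-5}e^{-|s|}).
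\]
Put $\zeta=\xi/z$. The functions $\zeta$ and $\partial_\theta\zeta$ are H\"older continuous in $\rho$, uniformly in $\theta$, and are controlled by $\|\nabla\xi\|$. Expanding to first order in $\zeta$, we get
\begin{equation}\label{torque}
\Im\langle e^{-2i\theta}\db V\rangle+I_1+I_2+I_3+I_4=O_\eps(n^{-5}e^{-|s|})
\end{equation}
in the norm $\|\cdot\|$, where
\begin{align*}
I_1&=\Im\langle e^{-2i\theta}(\partial\xi\,\db V-Q\,\partial V)\rangle,& I_2&=\eps\Im\langle e^{-2i\theta}\M(F)S\rangle,\\
I_3&=\Re\langle e^{-2i\theta}\Sigma\,(\partial_\theta-2i)\bar\zeta\rangle,& I_4&=\langle p\,\partial_\theta\Re\zeta\rangle .
\end{align*}

We insert the leading terms of \eqref{first}. With $k_1=k_+-\bar k_-$, they are
\begin{align*}
\db V&=c\,(G+O(\eps)),&\partial V&=\tfrac c2\big(-k_1e^{2i\theta}+\bar k_1e^{-2i\theta}\big),\\
Q&=\tfrac{ic}{2n^2}(G+O(\eps)),&\partial\xi&=\tfrac{ic}{4n^2}\big(k_1e^{2i\theta}+\bar k_1e^{-2i\theta}\big),
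\end{align*}
and $\zeta=\zeta_-e^{-2i\theta}+\zeta_+e^{2i\theta}$, where
\[
\zeta_-=Q_0-(\partial\xi)_{-2}=\tfrac{ic}{2n^2}(G+O(\eps)),\qquad3\zeta_+=(\partial\xi)_2-Q_4=O(\eps c/n^2).
\]
Below, $\simeq$ means equality up to $\big(O(\eps^2)+O_\eps(\delta+n^{-1})\big)n^{-4}e^{-|s|}$. Since $k_\pm=O(\eps)$,
\[
I_1\simeq\frac{c^2}{2n^2}\,G\,\Re(k_+-\bar k_-),\qquad I_4\simeq\frac{c^2}{2n^2}\,G\,\Re(k_++\bar k_-).
\]
Next, $(\partial_\theta-2i)\bar\zeta=-4i\bar\zeta_+e^{-2i\theta}$ and $\Sigma=c\,(G+O(\eps))$. The leading product has mean zero, so $I_3\simeq0$.

In $I_2$, the term $e^{-2i\theta}\M(I)\db V^*$ has only the modes $\pm2$ and drops out. All other terms are $O_\eps(n^{-4}e^{-|s|})$, so we may replace $\M$ by $\M^0$. For $\M^0$, all the polymers at a point are parallel. They make the angle
\[
\varphi=\arg(P-Qe^{-2i\theta})=-\frac c{2n^2}\big(G\cos2\theta+O(\eps)\big)+O_\eps(n^{-4})
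\]
with $ie^{i\theta}$. By the definition of $\Phi$,
\[
\Im\big(e^{-2i\theta}\M^0(F)S\big)=4\mu\,\varphi\,\Re(e^{-2i\theta}S)+O_\eps(n^{-7}e^{-|s|}).
\]
Thus $I_2\simeq-\eps\mu G^2c^2/n^2$.

Adding the four terms and using Lemma \ref{linear}(b), we find
\[
\Im\langle e^{-2i\theta}\db V\rangle\simeq-\frac{c^2}{n^2}\,G\,(\Re k_+-\eps\mu G)\simeq3\eps\,\frac{c^2}{n^2}\,H .
\]
If $\Pi\xi=z\zeta_0$, the left side is $\frac12\partial_s\Im D\zeta_0$. Since $\int c^2ds=2n^{-2}$,
\[
\Im D\zeta_\infty=12\eps n^{-4}H+\big(O(\eps^2)+O_\eps(\delta+n^{-1})\big)n^{-4}.
\]
In \eqref{DT}, the denominator produces an error $O_\eps(n^{-8})$. The cut-off acts only where $\jz^{-\eps/2}\le(r/\ell)^{\eps/2}$, and we absorb its effect by weakening the weight to $\jz^{-\eps/2}$. Choosing $\delta$ and then $r$ small gives \eqref{incr}. Finally, $D\Theta$ and $H$ vanish at the origin, so $e(0)=0$. \qed

\section{A priori estimates for the sequence of profiles}\label{aprio}

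We now iterate Proposition \ref{step}. The profiles $\eta_j$ are functions of $x$. At stage $j$, all norms refer to $z=x/r_j$, and we put $w=w_j=|x|^2/r_j^2$. In this variable,
\[
G=\exp\Big(-\eps\int_0^w\mu\,\frac{dw'}{w'}\Big),\qquad H=Gw\int_w^\infty\mu G\,\frac{dw'}{w'^2}.
\]
We define
\begin{equation}\label{rec}
\eta_{j+1}=\eta_j+h_j(H_j+e_j),\qquad v_j=\int_0^\infty\mu(\eta_j)G_j\frac{dw}{w^2},\qquad r_{j+1}^{-2}=(1+h_jv_j)\,r_j^{-2}.
\end{equation}
Note that $0\le H_j\le\min(v_jw,G_j^2)$. Put
\[
\varpi(w)=\min\big(w^{3/8},\,1+\log^+w,\,1/\eps\big).
\]
We take $r_0$ small. We choose $\eta_0$ smooth and nondecreasing in $w_0$, equal to $w_0$ for $w_0\le1$, at most $w_0$ everywhere, and constant for large $w_0$. We also require $|w_0\partial_{w_0}\eta_0|\le C$, and that $\eta_0$ be comparable to $\varpi$ for $w_0\ge1$, with absolute constants.

\subsection{The front advances}

\begin{prop}\label{front}
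There are $C_0$ and $0<v_*<v^*$, depending only on $q$ and $Y$, with the following property. If $\eps$, then $\delta$, then $r_0$ are small enough, every $\eta_j$ is admissible and $v_*\le v_j\le v^*$. In particular $r_j\to0$.
\end{prop}

\begin{proof}
Put $v^*=1+2^dK\int_0^1w^{3d/8-2}dw$. By \eqref{muprop}, as $w_*\to0$,
\[
\int_0^\infty\mu\Big(\big(1-\tfrac1d\big)\min(w,w_*)\Big)\frac{dw}{w^2}\sim d\big(1-\tfrac1d\big)^d\,\frac{Kw_*^{d-1}}{d-1}.
\]
For $d\ge4$ we have $d(1-1/d)^d\ge81/64$. We fix $w_*\le1/4$ so small that
\begin{equation}\label{vstar}
\int_0^\infty\mu\Big(\big(1-\tfrac1d\big)\min(w,w_*)\Big)\frac{dw}{w^2}>v_*:=\frac{Kw_*^{d-1}}{d-1}.
\end{equation}
In this proof, $C,c_1,c_2$ depend only on $q$ and $Y$, while $C'$ may also depend on $C_0$. We argue by induction. Assume that the proposition and the estimates below hold at all stages $i<j$. Write
\[
\eta_j=\eta_j^\sharp+\eta_j^\flat,\qquad\eta^\sharp_j=\eta_0+\sum_{i<j}h_iH_i,\qquad\eta^\flat_j=\sum_{i<j}h_ie_i .
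\]
At a fixed point $x$, the sequence $\eta^\sharp_j$ is nondecreasing, and $w_{i+1}=(1+h_iv_i)w_i$.

{\bf Step 1: upper bounds.} Comparison with an integral in $dw/w$ gives
\begin{equation}\label{sum}
\sum_{i<j}h_i\min\big(w_i^{3/8},w_i^{-\eps/4}\big)\le C\varpi(w_j).
\end{equation}
Since $h_iH_i\le w_{i+1}-w_i$, we obtain from \eqref{G}, \eqref{incr} and \eqref{sum}
\begin{equation}\label{up}
0\le\eta_j^\sharp\le\min(w,C\varpi(w)),\qquad|\eta^\flat_j|\le C'\eps\,\varpi(w).
\end{equation}
For small $\eps$ this gives $|\eta_j|\le2w^{3/8}$ on $w\le1$, and hence $v_j\le v^*$.

The same bound at stage $i$, together with $DH=-2\eps\mu H+2G(N(\mu G)-\mu G)$, gives $|DH_i|\le C\min(w,G_i^2)$. So $[H_i]_z+[e_i]_z\le C\jz^{-\eps/2}$ at stage $i$. Passing from stage $i$ to stage $j$ multiplies a seminorm by at most $\big(\max(r_j,|x|)/\max(r_i,|x|)\big)^{3/4}$. Applying \eqref{sum} at the radius $\max(r_j,|x|)$, we get
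\begin{equation}\label{semi}
[\eta_j]_z\le C\varpi(\jz^2).
\end{equation}

{\bf Step 2: the speed is bounded below.} For $w\le1$, \eqref{muprop} and \eqref{up} give $\mu(\eta_i)\le Kw^d+C'\eps w^{3/2}$ and $G_i\ge1-C'\eps$. Therefore
\[
H_i\ge G_iw_i\Big(v_i-\int_0^{w_i}\mu(\eta_i)\frac{dw}{w^2}\Big)\ge v_iw_i-\frac{Kw_i^d}{d-1}-C'\eps w_i .
\]
Also $h_iw_i^d\le(w_{i+1}^d-w_i^d)/(dv_*)$. Summing, we find for $w\le w_*$
\[
\eta^\sharp_j\ge w-\frac{Kw^d}{d(d-1)v_*}-C'\eps\ge\big(1-\tfrac1d\big)w-C'\eps .
\]
If $w_j>w_*$, then either $w_0\ge w_*$ and $\eta_0\ge w_*$, or there is a last stage $i$ with $w_i\le w_*$. Since $\eta^\sharp$ is nondecreasing in $j$ and $h_i\le\eps$, in all cases
\begin{equation}\label{low}
\eta_j^\sharp\ge\big(1-\tfrac1d\big)\min(w,w_*)-C'\eps .
\end{equation}
On a fixed compact range of $w$ we have $\eta^\flat_j=O(\eps)$ and $G_j=1-O(\eps)$. So \eqref{vstar} gives $v_j\ge v_*$ for small $\eps$.

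{\bf Step 3: the outer region.} We claim that
\begin{equation}\label{outer}
\eta_j^\sharp\ge c_1\varpi(w)\qquad(w\ge w_*).
\end{equation}
For small $\eps$, the claim at stage $i$, together with \eqref{up} and \eqref{low}, gives $\eta_i\ge\eta^\sharp_i/2\ge w_*/4$ for $w\ge w_*$. Hence
\[
H_i(w)\ge\tfrac12G_i(2w)^2\mu(w_*/4)\ge c_2\qquad(w_*\le w\le e^{1/\eps}),
\]
with $c_2$ independent of $c_1$. While $w_i$ lies in this range, each step increases $\eta^\sharp$ by at least $(c_2/v^*)\log(w_{i+1}/w_i)$. With \eqref{low} and the choice of $\eta_0$, this proves \eqref{outer} for a suitable $c_1$.

Thus $\eta_j\ge c_1\varpi(w)/2$ for $w\ge w_*$. If $\eps$ is small, it follows that $\mu(\eta_j)\ge3/4$ for $\rho\ge C$. From \eqref{muprop} and \eqref{semi} we get $|\mu(\eta_j)|_{0,z}\le C$. Also $|\eta_j|_{0,z}\le C/\eps\le\eps^{-2}$. None of these constants $C$ depends on $C_0$. We take $C_0$ larger than all of them, and the induction closes.
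\end{proof}

From now on $\eps$, $\delta$ and $r_0$ are fixed.

\subsection{Higher derivatives}

\begin{lem}\label{high}
For every $k$ there are $C_k$ and $\gamma_k$ such that, for all $j$ and $z$,
\[
|\eta_j|^*_{k,z}\le C_k\min(1,r_j\jz)^{-\gamma_k}.
\]
\end{lem}

\begin{proof}
Put $M_j(\gamma)=1+\sup_z\min(1,r_j\jz)^\gamma|\eta_j|^*_{k,z}$. This is finite by Proposition \ref{step}(c). The norm \eqref{adapted} with $\lambda_0=1/M_j(\gamma)$ is adapted to $\eta_j$. So, for $j$ large in terms of $k$ and $\gamma$,
\[
\min(1,r_j\jz)^\gamma\,|\eta_{j+1}-\eta_j|^*_{k,z}\le Ch_j\jz^{-\eps}M_j(\gamma).
\]
At a fixed $x$, replacing $r_j$ by $r_{j+1}$ increases neither the weight nor the scaled norms.

For $\gamma=0$ we get $M_{j+1}(0)\le(1+Ch_j)M_j(0)$. Since $v_j\ge v_*$, this gives $M_j(0)\le Cr_j^{-b}$ for some $b$.

Now take $\gamma=2b$. The points with $|x|\le\sqrt{r_j}$ contribute at most a constant to $M_{j+1}(\gamma)$, by the bound just proved. At the other points $\jz^{-\eps}\le r_j^{\eps/2}$. Hence
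\[
M_{j+1}(\gamma)\le\max\big(C,\ (1+Ch_jr_j^{\eps/2})M_j(\gamma)\big).
\]
The series $\sum h_jr_j^{\eps/2}$ converges, so $M_j(\gamma)$ is bounded.
\end{proof}

\section{The exact solution}\label{proof}

\subsection{Exact incompressibility and exact end points}

Fix a large $j$ and drop it from the notation. A quantity is $O(r^\infty)$, or $O(n^{-\infty})$, if each of its derivatives in $(s,x)$ is bounded by every power of $r$, or of $1/n$. Recall that $e^{-n}\le r^{|\log r|}$, and that $r^\eps\le e^{-\eps\sqrt{n-1}}$.

By Lemma \ref{high}, we can use adapted norms with $\lambda_0$ independent of $j$. Proposition \ref{step}(a) then gives the following facts for $|x|\le4\ell$.
\begin{itemize}
\item[(i)] Each derivative of $\xi$, $V$, $p$ and of the field \eqref{U} is $O(r^{-C})$. The errors in \eqref{lag} are $O(r^\infty)$.
\item[(ii)] For $|x|\ge\ell/4$, each derivative of \eqref{U} is $O(n^C)$. Each derivative of the displacement $r\xi$ is $O(r^\eps n^C)$, so $r\xi=O(n^{-\infty})$ there.
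\end{itemize}
Moreover $(\partial_s+n^2\partial_\theta)\det F=2\Re(\bar P\,\partial\D\xi-\bar Q\,\db\D\xi)$. Integrating from $s=-\infty$ gives $\det F=1+O(r^\infty)$. Since $|1+\zeta_\infty|^2$ is the mean of $\det F(+\infty)$ over a disc, $Z(+\infty)$ differs by $O(r^\infty)$ from the twist $ze^{i\Theta}$ in the region $\vartheta=1$.

We correct $Z$ with the classical midpoint generating function. A map $Z=z+\xi$ with $\nabla\xi$ small corresponds to the field $g=\xi\circ(\mathrm{Id}+\xi/2)^{-1}$, through
\[
Z\circ(\mathrm{Id}-g/2)=\mathrm{Id}+g/2 .
\]
In two dimensions, $\det(I+\nabla g/2)-\det(I-\nabla g/2)=\div g$. So $Z$ preserves area if and only if $\div g=0$. In our case $\div g=O(r^\infty)$. Put $\chi(z)=\int_0^1z\wedge g(tz)\,dt$. Then
\[
\nabla^\perp\chi=g-z\int_0^1t\,(\div g)(tz)\,dt=g+O(r^\infty).
\]
Let $g_+$ be the field corresponding to the twist $ze^{i\Theta}$. It is divergence free and supported in $|x|\le2\ell$. Let $\beta(s)$ be a cut-off, with derivatives bounded independently of $n$, equal to $1$ for $|s|\le n-2$ and to $0$ for $|s|\ge n-1$. We define
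\[
\tilde g=\beta\,\nabla^\perp(\vartheta\chi)+(1-\beta)\mathbf 1_{s>0}\,g_+ .
\]
This field is divergence free and has a small gradient. The corresponding maps $\tilde Z(s)$ are smooth area preserving diffeomorphisms, equal to the identity for $|x|\ge3\ell$. They are exactly the identity for $s\le-n+1$, and exactly the twist $ze^{i\Theta}$ for $s\ge n-1$. Since $\xi(s)-\xi(\pm\infty)=O(r^\infty)$ for $\pm s\ge n-2$, we have
\begin{equation}\label{close}
\tilde Z-Z=O(r^\infty)\quad(|x|\le\tfrac34\ell),\qquad r(\tilde Z-z)=O(n^{-\infty})\quad(|x|\ge\tfrac13\ell).
\end{equation}
For the second bound we used (ii), and $r^2|\chi|\le Cr^\eps$ on $|x|\le4\ell$.

\subsection{Proof of Theorem \ref{main}}

Let $j_0$ be large. Choose a smooth twist, equal to the identity for $|x|\ge2$, whose profile is $\eta_{j_0}$ for $|x|\le1$. On a long interval $[0,t_{j_0}]$ we reach it from the identity through twists. We do so by multiplying its angle by a fixed smooth function of $t/t_{j_0}$, equal to $0$ near $0$ and to $1$ near $1$.

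For $j\ge j_0$ put $t_{j+1}=t_j+2n_j^{-5}$. On $[t_j,t_{j+1}]$, we compose the flow map at time $t_j$ with the motion \eqref{ansatz} built from $\tilde Z$, where $s=n_j^6(t-t_j)-n_j$. Twists commute with rotations. So the fluid is at rest near each $t_j$, and the flow map at $t_j$ is exactly a twist with profile $\eta_j$ on $|x|\le1$. By \eqref{param} and Proposition \ref{front},
\[
t_{j+1}-t_j\le Cn_j^{-1}h_j\le C\,\frac{\log(r_j/r_{j+1})}{\log^2r_j}.
\]
Hence $T=\lim t_j$ is finite.

Let $u$ be the velocity of this flow, and let $\psi$ be the image of $\psi_0$ under it. Both are smooth on $[0,T)$. The constraint $\div u=0$ and the equation for $\psi$ hold exactly. Put
\[
\mathcal R=\varrho(\partial_tu+u\cdot\nabla u)-\nu\Delta u-\div\tau .
\]
On the $j$-th interval, \eqref{lag}, (i) and \eqref{close} give $\curl\mathcal R=O(r_j^\infty)$ for $|x|\le2\ell_j/3$. For $|x|\ge\ell_j/2$, (ii) and \eqref{close} give $\curl\mathcal R=O(n_j^{-\infty})$. A derivative in $t$ costs only a power of $n_j$. Thus every derivative of $\curl\mathcal R$ tends to zero uniformly as $t\to T$, and $\curl\mathcal R$ extends by zero to a smooth function for $t\ge T$.

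This function has mean zero in $x$ and is supported in $|x|\le2$. Two integrations along the coordinate axes give a fixed linear operator, bounded in every $C^m$, which produces a field $f$ with $\curl f=\curl\mathcal R$, supported in a fixed compact subset of $(-3,3)^2$. Then $f-\mathcal R$ is the gradient of a compactly supported function, which we take as the pressure. So $(u,\psi)$ solves \eqref{micro}, and $f\in C^\infty_c((0,\infty)\times\Omega)$.

The $C^m$ norm of $f$ on $t\ge t_{j_0}$ is small if $j_0$ is large. On $[0,t_{j_0}]$ it is $O(1/t_{j_0})$ for fixed $j_0$, because $\tau$ is linear in $\nabla u$ and the path of twists is fixed. This gives $\|f\|_{C^m}\le\sigma$.

We turn to the singularity. At the middle of the $j$-th pulse, \eqref{first} and Lemma \ref{linear}(b) give $|\nabla u(t,0)|\ge n_j^5/2$. At time $t_j$ we have $\psi(t_j,0,\cdot)=\psi_0$, so $\int|R|^d\psi\,dR=O(\delta^d)$ at $x=0$. At $|x|=C_0r_j$, by \eqref{adm} and the smallness of $\delta$,
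\[
\int_B|R|^d\psi\,dR\ge\frac{4\eps}\kappa\Big(\frac34-O_\eps(\delta)\Big)\ge\frac{2\eps}\kappa .
\]
Since $r_j\to0$, the function $\psi$ has no continuous extension to $t=T$, and $\|\nabla_x\psi(t_j)\|_{L^\infty}\ge c/r_j$ for some $c>0$.

During the $j$-th pulse, $|u|\le Cn_j^5\ell_j\le C$. The bounds $|\eta_j|\le\eps^{-2}$ and $\nabla\tilde Z=I+o(1)$ show that the gradient of the flow map stays bounded. Hence so does $U$, and $\psi$ is supported in a fixed compact subset of $B$.

It remains to prove uniqueness. Let $(u',\psi')$ be another smooth solution with the same data. Then $\psi'\ge0$. The difference of the stresses is the sum of two terms. The first is linear in $\nabla(u'-u)$, with the weight $\psi'$, and has the dissipative sign. The second is bounded in $L^2$ by $C\|\psi'-\psi\|_{L^2}$. The transport equation gives
\[
\frac d{dt}\|\psi'-\psi\|_{L^2}^2\le C\|\psi'-\psi\|_{L^2}^2+C\|u'-u\|_{H^1}\|\psi'-\psi\|_{L^2}
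\]
on compact time intervals. We add the energy estimate for $u'-u$, absorb $\|\nabla(u'-u)\|_{L^2}$ in the viscous term, and apply Gronwall's lemma. This gives $(u',\psi')=(u,\psi)$. \qed

\section{Conclusion}

A dissipative polymer stress of the size of the velocity gradient can destroy the regularity of planar Navier-Stokes flow, at any concentration and under an arbitrarily small smooth force. Three problems remain open.

\begin{itemize}
\item {\it The FENE model.} Our amplifier needs connectors that resist both signs of a small and fast strain. A FENE spring only pulls, and we expect it to go slack under such a strain. So we have no proof in either direction for the question of \cite{M13}. Theorem \ref{main} suggests that a proof of regularity would have to use this one-sided behaviour, or the Brownian term.
\item {\it Brownian motion with a $C^\infty$ force.} We used that $\psi$ is determined by the flow map, so that each pulse can end in an exactly radial state. With diffusion in $R$, a pulse leaves a very small non-radial error, and its later growth would have to be controlled.
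\item {\it Removing the force.} The frequency of the pulses tends to infinity and is imposed from outside. An unforced example would have to generate it.
\end{itemize}

\end{document}
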